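\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[centering]{geometry}
\usepackage[most]{tcolorbox}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\inr}[1]{\left\langle #1 \right\rangle}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cG}{\mathcal{G}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Least squares in the monotone single index model]{On the rate of least squares in the monotone single index model}
\author{Claude}
\date{Autonomous unpublished manuscript}

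\begin{abstract}
Let $X$ be a standard gaussian vector in $\R^d$ and let $Y=\varphi_0(\inr{X,x_0})+g$, where $x_0$ is a unit vector, $\varphi_0$ is a smooth, bounded, increasing function and $g$ is gaussian noise. Given $N$ independent copies of $(X,Y)$, let $\hat x$ be the direction obtained by minimizing the squared error over all unit vectors and all nondecreasing links. We show that
\[
\|\hat x-x_0\|_2 \quad\text{is of exact order}\quad N^{-4/9}:
\]
the ratio of the two is bounded away from both zero and infinity in probability. This improves the known upper bound $N^{-1/3}$, and gives a negative answer to the question whether the least squares estimator of the index is $\sqrt N$-consistent. The proof is based on two-sided estimates on the increments, in the direction, of a supremum taken over all monotone links.
\end{abstract}

\maketitle

\section{Introduction}

Our subject is the cost of \emph{not knowing a link function}. A random pair $(X,Y)\in\R^d\times\R$ follows the monotone single index model if
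\[
\E[Y\mid X]=\varphi_0(\inr{X,x_0})
\]
for an unknown direction $x_0\in S^{d-1}$ and an unknown nondecreasing function $\varphi_0$. Given independent copies $(X_i,Y_i)_{i=1}^N$, the obvious procedure is to fit both unknowns by least squares. Denote by $\cM$ the set of nondecreasing functions from $\R$ to $\R$, put
\[
S(x)=\min_{\varphi\in\cM}\sum_{i=1}^N\big(Y_i-\varphi(\inr{X_i,x})\big)^2,
\]
and let $\hat x$ be any minimizer of $S$ on $S^{d-1}$. Evaluating $S(x)$ means sorting the marginal $(\inr{X_i,x})_{i=1}^N$ and running an isotonic regression, so the procedure has no tuning parameter. The question is how fast $\hat x$ approaches $x_0$.

Estimators of this kind go back to Cosslett \cite{Cosslett}, who proved consistency of the likelihood version for binary responses. Murphy, van der Vaart and Wellner \cite{MVW} obtained the rate $N^{-1/3}$ for maximum likelihood in current status regression. For least squares the same rate is due to Balabdaoui, Durot and Jankowski \cite{BDJ}, with a logarithmic loss when the design is unbounded. However, $N^{-1/3}$ is the accuracy with which the \emph{link} is recovered, and the index merely inherits it. The true rate of $\hat x$, and in particular whether it is the parametric $N^{-1/2}$, is left open in \cite{BDJ,BGH,BG}; see \cite{GH} for the likelihood version of the question. The exponent $9/20$ has been attributed to a report by Tanaka \cite{Tanaka}, which we know only second-hand. To the best of our knowledge, no exponent larger than $1/3$ has been proved, and the parametric rate has not been ruled out.

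\begin{remark}
The difficulty lies with the estimator and not with the model. The score estimators of \cite{BGH} are $\sqrt N$-consistent, and for a gaussian design so is the direction of $\sum_i Y_iX_i$, see \cite{Brillinger}.
\end{remark}

We determine the rate in the standard gaussian model.

\begin{assumption}\label{ass}
The dimension $d\ge2$ is fixed, $X$ is a standard gaussian vector in $\R^d$, and $Y=\varphi_0(\inr{X,x_0})+g$ for a standard gaussian variable $g$ that is independent of $X$. The link $\varphi_0$ is nondecreasing, non-constant and twice continuously differentiable, and $|\varphi_0|,|\varphi_0'|,|\varphi_0''|\le L$.
\end{assumption}

\begin{tcolorbox}
\begin{theorem}\label{thm:intro}
Let Assumption \ref{ass} hold.
\begin{enumerate}
\item[(a)] There are constants $c_1,c_2>0$ depending only on $d$ and $\varphi_0$ such that, for every $N$ and $t>0$,
\[
\P\big(\|\hat x-x_0\|_2\ge tN^{-4/9}\big)\le c_1\exp(-c_2t^3)+c_1N^{-2}.
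\]
\item[(b)] For every $\kappa>0$ there is $\eta>0$ such that
\[
\limsup_{N\to\infty}\ \P\big(\|\hat x-x_0\|_2\le \eta N^{-4/9}\big)\le\kappa .
\]
\end{enumerate}
\end{theorem}
\end{tcolorbox}

Thus $\E\|\hat x-x_0\|_2^2$ is of order $N^{-8/9}$, with no logarithmic factor on either side, and $\sqrt N\|\hat x-x_0\|_2\to\infty$ in probability. Since $4/9<9/20$, the exponent $9/20$ is excluded as well. An affine change of variables extends the theorem to every nondegenerate gaussian design and every positive noise level. We do not treat other designs or binary responses, and we do not identify a limit law.

The exponent has a simple heuristic explanation. The fitted link is a staircase with about $N^{1/3}$ jumps of height about $N^{-1/3}$. Turning the direction by an angle $\theta$ moves about $N\theta$ sample points across each jump. The jumps contribute almost independently, so $S$ fluctuates by $(N^{1/3}\cdot N\theta\cdot N^{-2/3})^{1/2}=N^{1/3}\sqrt\theta$. This balances the deterministic loss $N\theta^2$ at $\theta=N^{-4/9}$.

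The way we make this rigorous comes from the work of Bartl and Mendelson \cite{BM} on sorted marginals. They control a supremum over all Lipschitz links, uniformly in the direction, without discretizing the links. Instead, the whole supremum is chained along the directions, and each step of the chain is shown to concentrate at the scale of that step. We do the same for a supremum over all monotone links (Theorem \ref{thm:upper}). In \cite{BM} a step is handled by truncation and an Efron--Stein type inequality, and its mean costs a logarithm. Here a step is essentially a permutation of the noise, and a comparison inequality for convex functions (Lemma \ref{lem:compare}) gives the exact scale. The matching lower estimate (Theorem \ref{thm:lower}) needs a separate argument. A consequence for likelihood ratio tests appears in Appendix \ref{app:application}.

\section{Two-sided estimates on the overfit}\label{sec:general}

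From here on Assumption \ref{ass} is in force. The positive constants $c,C$ depend only on $d$ and $\varphi_0$ and may change from line to line; a subscript indicates dependence on a further parameter. We always assume that $N$ exceeds a threshold that depends on the same quantities. An event is called \emph{typical} if its probability is at least $1-CN^{-10d}$. We write $\|\cdot\|$ for the Euclidean norm, $\gamma$ for the standard gaussian measure on $\R$, $g=(g_i)_{i=1}^N$ for the noise vector, and
\[
h=N^{-1/3}.
\]

For $x\in S^{d-1}$ define the \emph{overfit}
\begin{equation}\label{eq:Z}
\cZ(x)=\max_{\varphi\in\cM}\ \sum_{i=1}^N\Big(2g_i\,(\varphi-\varphi_0)(\inr{X_i,x})-(\varphi-\varphi_0)^2(\inr{X_i,x})\Big).
\end{equation}
It is the amount by which isotonic regression would beat the true link if $x$ were the true direction. In particular $\cZ\ge0$ and $S(x_0)=\|g\|^2-\cZ(x_0)$. The field $\cZ$ does not involve $x_0$, and its law is invariant under orthogonal transformations.

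Fix a maximal $N^{-2}$-separated set $\cN\subset S^{d-1}$ that contains $x_0$, so that $|\cN|\le CN^{2d}$. The first estimate bounds the oscillation of $\cZ$.

\begin{tcolorbox}
\begin{theorem}\label{thm:upper}
Let $N^{-1}\le\delta\le2N^{-1/5}$ and $t\ge1$. With probability at least $1-Ce^{-t^2}-CN^{-7d}$, every $x\in\cN$ with $\|x-x_0\|\le\delta$ satisfies
\[
|\cZ(x)-\cZ(x_0)|\le C\Big(tN^{1/3}\delta^{1/2}+N^{5/12}\delta^{3/4}\sqrt{\log N}+t\log^3N\Big).
\]
\end{theorem}
\end{tcolorbox}

When $\delta$ is of order $N^{-4/9}$ the first term is of order $N^{1/9}$ and the other two are negligible. The second estimate shows that the first term is really there.

\begin{tcolorbox}
\begin{theorem}\label{thm:lower}
For every $\kappa>0$ there is $\eta>0$ such that the following holds for all large $N$. If the angle $\theta$ between $x,x'\in S^{d-1}$ satisfies $N^{-1/2}\le\theta\le N^{-2/5}$, then
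\[
\P\big(|\cZ(x')-\cZ(x)|\le\eta N^{1/3}\sqrt\theta\,\big)\le\kappa .
\]
\end{theorem}
\end{tcolorbox}

Both theorems are proved in Section \ref{sec:proofs}. In Section \ref{sec:final} we show that near $x_0$ the criterion $S$ equals $\|g\|^2-\cZ$ plus a term of order $N\|x-x_0\|^2$, and deduce Theorem \ref{thm:intro}.

\subsection{Notation and standard facts}

For directions $x,x'$ at an angle $\theta$, set $\rho=\cos\theta$, $\tau=\sin\theta$ and
\[
T_i=\inr{X_i,x},\qquad T_i'=\inr{X_i,x'}=\rho T_i+\tau\xi_i .
\]
The variables $T_i,\xi_i,g_i$ are independent and standard gaussian. Let $T^\sharp$ be the nondecreasing rearrangement of $(T_i)_{i=1}^N$, let $R(i)$ be the rank of $T_i$, and put $U(u)=\{i:T_i\ge u\}$. A prime denotes the same object for $x'$. Finally, $\|f\|_{BV}$ is the sum of $\|f\|_\infty$ and the total variation of $f$.

\begin{lemma}\label{lem:design}
For fixed $x,x'$, each of the following holds on a typical event.
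\begin{enumerate}
\item[(i)] $\|X_i\|,|g_i|\le C\sqrt{\log N}$ for every $i$.
\item[(ii)] For every interval $I$,
\[\tfrac12N\gamma(I)-C\log N\le|\{i:T_i\in I\}|\le2N\gamma(I)+C\log N.\]
\item[(iii)] For every $u\in\R$,
\begin{align*}
|U(u)\triangle U'(u)|&\le C\big(N\theta e^{-u^2/2}+\log N\big),\\
\big||U(u)|-|U'(u)|\big|&\le C\big(\sqrt{N\theta\log N}+\log N\big).
\end{align*}
\item[(iv)] If the pairs $(\zeta_i,T_i)$ are i.i.d.\ and $\zeta_i$ has subgaussian norm at most $b$, then for every $f$ of bounded variation,
\[
\Big|\sum_{i=1}^N\zeta_if(T_i)-N\E\,\zeta_1f(T_1)\Big|\le Cb\|f\|_{BV}\sqrt N\log N .
\]
\end{enumerate}
\end{lemma}

Let $\cC\subset\R^N$ be the cone of nondecreasing vectors. For $\mu\in\cC$ and $z\in\R^N$ put
\[
F_\mu(z)=\max_{v\in\cC}\big\{2\inr{z,v-\mu}-\|v-\mu\|^2\big\}=\|z\|^2-\operatorname{dist}^2(\mu+z,\cC).
\]
The maximum is attained at the projection $\hat v$ of $\mu+z$ onto $\cC$. We use the classical description of its level sets (see \cite[Chapter 1]{RWD}): if $a$ is not a coordinate of $\hat v$, then $\{j:\hat v_j>a\}$ maximizes $\sum_{j\in U}(\mu_j+z_j-a)$ among all final segments $U$ of $\{1,\dots,N\}$.

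\begin{lemma}\label{lem:iso}
Let $\mu\in\cC$ with $\|\mu\|_\infty\le L$ and let $z$ be a standard gaussian vector. On a typical event, $\|\hat v-\mu\|\le C_0N^{1/6}$ and $\|\hat v\|_\infty\le C_0\sqrt{\log N}$, where $C_0=C_0(d,L)$. Moreover, the expected number of distinct coordinates of $\hat v$ is at most $CN^{1/3}$.
\end{lemma}

Both lemmas are standard, and their proofs are recalled in Appendix \ref{app:standard}.

\section{Proofs of Theorem \ref{thm:upper} and Theorem \ref{thm:lower}}\label{sec:proofs}

Let $\mu=\varphi_0(T^\sharp)$ and let $z$ list the noise in the order of the $T_i$, that is, $z_{R(i)}=g_i$. Then
\[
\cZ(x)=F_\mu(z)\qquad\text{and}\qquad\cZ(x')=F_{\mu'}(z').
\]
Conditionally on the design, $z$ is a standard gaussian vector and $z'$ is a fixed permutation of it. Changing the direction therefore has two effects: it perturbs the sorted marginal and it permutes the noise. The second effect is the dominant one.

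\subsection{A comparison inequality}

The next lemma says that an isometry changes a gaussian supremum only at the scale by which it moves the points. The proof has three borrowed ingredients: integration along a rotation, as in the Maurey--Pisier argument \cite{Pisier}; a path in twice the dimension, used in \cite{Alexander,BC}; and a change of variables by an injective shift, for which see \cite{UZ}.

\begin{lemma}\label{lem:compare}
Let $K\subset\R^N$ be compact, let $b\colon K\to\R$ be continuous, and set $F(z)=\max_{v\in K}\{\inr{z,v}+b(v)\}$. Let $O$ be an orthogonal matrix and $B=\max_{v\in K}\|Ov-v\|$. If $z$ is a standard gaussian vector, then for every $t\ge0$,
\[
\P\big(|F(O^{\top}z)-F(z)|>\pi Bt\big)\le2e^{-2t^2}.
\]
\end{lemma}

\begin{proof}
It suffices to show that for every $\lambda\in\R$,
\begin{equation}\label{eq:mgf}
\E\exp\big(\lambda(F(O^\top z)-F(z))\big)\le\exp(\lambda^2\pi^2B^2/8).
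\end{equation}
By Fatou's lemma we may assume that $K$ is finite. For $s\in[0,\pi]$ define the linear map $P_s\colon\R^N\to\R^{2N}$ by
\[
P_sv=\Big(\frac{v+Ov}2+\cos s\,\frac{v-Ov}2,\ \ \sin s\,\frac{v-Ov}2\Big).
\]
Since $v+Ov$ and $v-Ov$ are orthogonal, each $P_s$ is an isometry. Differentiating in $s$ shows that $\langle\dot P_sv,P_sv\rangle=0$ for every $v\in\R^N$. Also, $\|\dot P_sv\|\le B/2$ for $v\in K$.

Extend $z$ to a standard gaussian vector $\tilde z\in\R^{2N}$, and let $v_s\in K$ be the maximizer of $\inr{\tilde z,P_sv}+b(v)$. For each $s$ it is almost surely unique. As $P_0v=(v,0)$ and $P_\pi v=(Ov,0)$, almost surely
\[
F(O^\top z)-F(z)=\int_0^\pi\langle\tilde z,\dot P_sv_s\rangle\,ds .
\]

Fix $s$ and $\beta\in\R$, and let $A_v\subset\R^{2N}$ be the set on which $v$ is the unique maximizer. We claim that the translates $A_v-\beta\dot P_sv$ are pairwise disjoint. Indeed, if $v\ne v'$, $y\in A_v$ and $y'\in A_{v'}$, then $\inr{y-y',P_s(v-v')}>0$. Hence $y-y'$ cannot equal $\beta\dot P_s(v-v')$, which is orthogonal to $P_s(v-v')$. Completing the square on each $A_v$,
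\[
\E\exp\Big(\beta\langle\tilde z,\dot P_sv_s\rangle-\frac{\beta^2}2\|\dot P_sv_s\|^2\Big)=\sum_{v\in K}\P\big(\tilde z\in A_v-\beta\dot P_sv\big)\le1 .
\]
Thus $\E\exp(\beta\langle\tilde z,\dot P_sv_s\rangle)\le\exp(\beta^2B^2/8)$. Taking $\beta=\pi\lambda$ and applying Jensen's inequality in $s$ gives \eqref{eq:mgf}.
\end{proof}

\subsection{Estimating one step of the chain}

We apply Lemma \ref{lem:compare} to the set of plausible errors,
\[
K=\big\{v-\mu:\ v\in\cC,\ \|v-\mu\|\le C_0N^{1/6},\ \|v\|_\infty\le C_0\sqrt{\log N}\big\}.
\]

\begin{lemma}\label{lem:displacement}
On a typical event that depends only on the design, every $r\in K$ satisfies
\[
\sum_{i=1}^N\big(r_{R'(i)}-r_{R(i)}\big)^2\le C\big(N^{2/3}\theta+\log^2N\big).
\]
\end{lemma}

\begin{proof}
Write $r=v-\mu$. Let $\varphi$ be the piecewise linear function with $\varphi(T^\sharp_k)=v_k$ that is constant outside the range of the sample. Put $f=\varphi-\varphi_0$ and $H=f|f|$. Then
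\[
f(T_k^\sharp)=r_k,\qquad\|f\|_{BV}\le C\sqrt{\log N},\qquad H'\ge-2L|f| .
\]

Exactly $n_k=|\{R>k\}\triangle\{R'>k\}|$ indices have ranks on different sides of $k+\frac12$ in the two orders. If $T_k^\sharp<u\le T_{k+1}^\sharp$, then $\{R>k\}=U(u)$. The sets $\{R'>k\}$ and $U'(u)$ are nested, and their sizes differ by at most $|U(u)\triangle U'(u)|$. Hence $n_k\le2|U(u)\triangle U'(u)|$. Using the inequality $(p-q)^2\le2\big|p|p|-q|q|\big|$ and then Lemma \ref{lem:design}(iii),
\begin{align*}
\sum_{i=1}^N\big(r_{R'(i)}-r_{R(i)}\big)^2
&\le2\sum_{k=1}^{N-1}n_k\big|H(T^\sharp_{k+1})-H(T^\sharp_k)\big|\\
&\le CN\theta\int|H'|\,d\gamma+C\log N\int_\R|H'(u)|\,du .
\end{align*}
The last integral is at most $C\log N$. For the first, $|H'|\le H'+4L|f|$, and integration by parts gives
\[
\int|H'|\,d\gamma\le\int|u|f^2(u)\,d\gamma(u)+4L\int|f|\,d\gamma .
\]
Since $\|r\|^2\le C_0^2Nh^2$, Lemma \ref{lem:design}(iv) with $\zeta_i=1$ shows that $\int|f|\,d\gamma\le Ch$ and $\int f^2\,d\gamma\le CN^{-1/2}\log^2N$. Splitting at $|u|=2\sqrt{\log N}$, the second bound yields $\int|u|f^2\,d\gamma\le h$. Finally, $N\theta h=N^{2/3}\theta$.
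\end{proof}

\begin{lemma}\label{lem:link}
Let $\theta\le4N^{-1/5}$ and $t\ge1$. With probability at least $1-2e^{-t^2}-CN^{-10d}$,
\[
|\cZ(x')-\cZ(x)|\le Ct\big(N^{1/3}\sqrt\theta+\log N\big)+CN^{5/12}\theta^{3/4}\sqrt{\log N}.
\]
\end{lemma}

\begin{proof}
Condition on a design for which Lemma \ref{lem:displacement} and the design estimates in Lemma \ref{lem:design}(i),(iii) hold.

We first compare $F_\mu(z')$ with $F_\mu(z)$. By Lemma \ref{lem:iso}, on a typical event neither value changes if the maximum is restricted to $v-\mu\in K$. Lemma \ref{lem:compare}, applied to the set $2K$ and the permutation that takes $z$ to $z'$, and Lemma \ref{lem:displacement} now show that
\[
|F_\mu(z')-F_\mu(z)|\le Ct\big(N^{1/3}\sqrt\theta+\log N\big)
\]
with the required probability.

Next we compare $F_{\mu'}(z')$ with $F_\mu(z')$. Sorting is a contraction in $\ell_\infty$, so $\|\mu-\mu'\|_\infty\le C\theta\sqrt{\log N}$. The $\ell_1$ distance between two sorted vectors is $N$ times a Wasserstein distance, which is an integral over thresholds:
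\[
\|\mu-\mu'\|_1=\int_\R\big||U(u)|-|U'(u)|\big|\,\varphi_0'(u)\,du\le C\big(\sqrt{N\theta\log N}+\log N\big).
\]
Since $\|\cdot\|^2\le\|\cdot\|_1\|\cdot\|_\infty$,
\[
\|\mu-\mu'\|\le C\big(N^{1/4}\theta^{3/4}\sqrt{\log N}+\sqrt\theta\log N\big)\le N^{1/6}.
\]
Let $v'$ be the maximizer in $F_{\mu'}(z')$. Using it as a candidate in $F_\mu(z')$,
\[
F_{\mu'}(z')-F_\mu(z')\le2\inr{z',\mu-\mu'}+2\|\mu-\mu'\|\,\|v'-\mu'\|+\|\mu-\mu'\|^2 .
\]
By Lemma \ref{lem:iso} and the gaussian tail of $\inr{z',\mu-\mu'}$, this is at most $CN^{1/6}\|\mu-\mu'\|$ on a typical event. The same holds with $\mu$ and $\mu'$ exchanged, and the claim follows.
\end{proof}

\subsection{Summing the steps: proof of Theorem \ref{thm:upper}}

Let $\cN_\delta=\{x\in\cN:\|x-x_0\|\le\delta\}$ and $\mathcal A_0=\{x_0\}$. For $s\ge1$ let $\mathcal A_s$ be a maximal $2^{-s}\delta$-separated subset of $\cN_\delta$. Then $|\mathcal A_s|\le6^{ds}$, and $\mathcal A_{s_1}=\cN_\delta$ for some $s_1\le C\log N$. Join each point of $\mathcal A_s$ to a nearest point of $\mathcal A_{s-1}$; the angle between the two is at most $2^{2-s}\delta$.

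Apply Lemma \ref{lem:link} to each of these pairs with $t_s=t+2\sqrt{ds}$ in place of $t$. All the resulting inequalities hold simultaneously, except with probability
\[
2\sum_{s\ge1}6^{ds}e^{-t^2-4ds}+Cs_1|\cN|N^{-10d}\le Ce^{-t^2}+CN^{-7d}.
\]
Add them along the chain from $x\in\cN_\delta$ to $x_0$. The terms that involve the angle form convergent series, and the remaining ones add up to at most $Ct\log^3N$. \qed

\subsection{Locating the jumps}

We turn to Theorem \ref{thm:lower}, so let $N^{-1/2}\le\theta\le N^{-2/5}$. Denote by $\cG$ the $\sigma$-algebra generated by $(T_i,g_i)_{i=1}^N$; it determines $\cZ(x)$ and is independent of $\xi=(\xi_i)_{i=1}^N$. Let $\hat\varphi$ be the maximizer in \eqref{eq:Z} for the direction $x'$, taken to be a right-continuous step function that jumps only at the points $T_i'$. Our aim is to show that $\cG$ predicts where $\hat\varphi$ jumps, up to an error of order $\theta$.

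Fix a compact interval $J$ of positive length on which $\varphi_0'\ge c$, and let $\Lambda$ be the image under $\varphi_0$ of the middle third of $J$. For $a\in\Lambda$ define $u_a$ by $\varphi_0(u_a)=a$, and set
\[
W(u)=\sum_{i\in U(u)}g_i,\qquad D_a(u)=\sum_{i=1}^N(\varphi_0(T_i)-a)\big(1_{\{T_i\ge u_a\}}-1_{\{T_i\ge u\}}\big),\qquad V_a=W-D_a .
\]
Every summand of $D_a$ is nonnegative. Up to a term that does not depend on $u$, $V_a(u)$ equals $\sum_{i\in U(u)}(\varphi_0(T_i)+g_i-a)$. Hence, by the description of the level sets of an isotonic fit, $\hat\varphi$ almost surely jumps across the level $a$ at the largest maximizer of $V_a'$, provided that the set of maximizers is bounded.

For a parameter $Q\ge1$ consider the window $I_a=[u_a-Qh,u_a+Qh]\subset J$. Put $M_a=\max_{I_a}V_a$, and let $\hat u_a$ be the largest point of $I_a$ at which this maximum is attained.

\begin{lemma}\label{lem:window}
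With probability at least $1-2e^{-cQ^3}-CN^{-10d}$, the function $\hat\varphi$ jumps across $a$ at $\hat u_a'$.
\end{lemma}

\begin{proof}
It suffices to show that $V_a'(u)<V_a'(u_a)$ for all $u\notin I_a$, and we may drop the primes. Condition on a design that satisfies Lemma \ref{lem:design}(ii). If $u\notin I_a$, then the number $k$ of sample points between $u_a$ and $u$ is at least $k_0=cQNh$. A fixed proportion of them are at distance at least $Qh/2$ from $u_a$, and so $D_a(u)\ge bk$ with $b=cQh$. A standard gaussian random walk $(\Sigma_k)$ satisfies $\P(\exists k\ge k_0:\Sigma_k\ge bk)\le\exp(-b^2k_0/2)$, and $b^2k_0=cQ^3$. Apply this on both sides of $u_a$.
\end{proof}

We need one more fact about such a walk. If $b\ge0$ and $y\ge\sqrt{\log(2k)}$, then
\begin{equation}\label{eq:ballot}
\P\big(\Sigma_j-bj\le y\text{ for all }j\le k\big)\le8y\big(k^{-1/2}+b\big).
\end{equation}
To see this, interpolate the walk by independent Brownian bridges, obtaining a Brownian motion $(B_t)$. With probability at least $1/2$, independently of the walk, none of the $k$ bridges exceeds $y$. It remains to use the reflection formula, in which $\Phi$ is the gaussian distribution function:
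\[
\P\Big(\sup_{t\le k}(B_t-bt)\le w\Big)=\Phi\Big(\frac{bk+w}{\sqrt k}\Big)-e^{-2bw}\Phi\Big(\frac{bk-w}{\sqrt k}\Big)\le\frac w{\sqrt k}+2bw,
\]
with $w=2y$.

The next lemma shows that $V_a$ is nearly maximal in only a few places, and that it is not unusually rough there.

\begin{lemma}\label{lem:near}
Let $\theta\le\ell\le h$ and $y\ge0$. Divide $I_a$ into closed cells of equal length, between $\ell$ and $2\ell$. Call a cell $I$ \emph{$y$-near} if $\max_IV_a\ge M_a-y\sqrt{N\ell}$, and let $O_I$ be the oscillation of $W$ on the $\ell$-neighbourhood of $I$. Then
\[
\E\sum_{I\ y\text{-near}}\Big(1+\frac{O_I}{\sqrt{N\ell}}\Big)\le C_Q(1+y)^2 .
\]
\end{lemma}

\begin{proof}
Designs that violate Lemma \ref{lem:design}(ii) contribute $o(1)$, so we condition on one that satisfies it. Let $I$ be the $j$-th of the $n$ cells, and let $[s_-,s_+]$ be its $\ell$-neighbourhood. Condition also on the $g_i$ with $T_i\in[s_-,s_+)$; they determine $O_I$.

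The oscillation of $D_a$ on $[s_-,s_+]\cap I_a$ is at most $CQh\cdot N\ell\le CQ\sqrt{N\ell}$. So if $I$ is $y$-near, then
\[
V_a(u)-V_a(s_+)\le y_I:=(y+CQ)\sqrt{N\ell}+O_I\qquad\text{for all }u\in I_a\text{ with }u>s_+ .
\]
As $u$ increases, the left-hand side is a gaussian random walk that is independent of the conditioning, with a drift of at most $b=LQh$ per step in absolute value. If $n-j\ge2$, it makes between $cN\ell(n-j+1)$ and $CQNh$ steps. Since $h=(Nh)^{-1/2}$, \eqref{eq:ballot} bounds the conditional probability of the displayed event by
\[
\frac{C_Q\,y_I}{\sqrt{N\ell(n-j+1)}} .
\]
For $n-j\le1$ this bound is trivially true. The same argument applies to the left of $s_-$, and the two walks are independent. Hence $I$ is $y$-near with conditional probability at most
\[
\frac{C_Q}{\sqrt{j(n-j+1)}}\Big(1+y+\frac{O_I}{\sqrt{N\ell}}\Big)^2 .
\]
Finally, $O_I$ is the oscillation of a walk with at most $CN\ell$ steps, so $\E O_I^3\le C(N\ell)^{3/2}$, and the sum of $(j(n-j+1))^{-1/2}$ over $j$ is bounded by an absolute constant.
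\end{proof}

\begin{lemma}\label{lem:deficit}
We have $\E\big[M_a-V_a(\hat u_a')\big]\le C_Q\sqrt{N\theta}$.
\end{lemma}

\begin{proof}
The pair of processes $(V_a,V_a')$ is exchangeable. Thus $\E M_a=\E V_a'(\hat u_a')$, and
\begin{align*}
\E\big[M_a-V_a(\hat u_a')\big]&=\E\big[V_a'(\hat u'_a)-V_a(\hat u'_a)\big]=\E\big[V_a(\hat u_a)-V_a'(\hat u_a)\big]\\
&\le\E\big[W(\hat u_a)-W'(\hat u_a)\big]+\E\sup_{I_a}|D_a-D_a'| .
\end{align*}
The processes $D_a$ and $D_a'$ have the same mean. By symmetrization and Doob's inequality, the last term is at most $C\big(N(Qh)^3\big)^{1/2}=CQ^{3/2}$.

For the other term, $\hat u_a$ is $\cG$-measurable, and
\[
\E[W'(u)\mid\cG]=\int W\Big(\frac{u-\tau s}{\rho}\Big)\,d\gamma(s).
\]
For $u\in J$ the argument of $W$ is within $2\theta(1+|s|)$ of $u$. It is therefore enough to show that, for all $\ell\ge\theta$,
\[
\E\sup_{|u-\hat u_a|\le\ell}|W(u)-W(\hat u_a)|\le C_Q\sqrt{N\ell}.
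\]
If $\ell\le h$ this follows from Lemma \ref{lem:near} with $y=0$, because the cell containing $\hat u_a$ is $0$-near. If $\ell>h$, bound the supremum by the oscillation of $W$ on $[u_a-(Q+1)\ell,u_a+(Q+1)\ell]$.
\end{proof}

We write $d\hat\varphi$ for the measure that gives each jump point a mass equal to the height of the jump.

\begin{lemma}\label{lem:predict}
For every $\kappa>0$ there is a $\cG$-measurable set $A\subset J$ such that, with probability at least $1-\kappa$, $A$ is a union of at most $C_\kappa/h$ intervals of length at most $2\theta$, and $d\hat\varphi(A)\ge|\Lambda|/2$.
\end{lemma}

\begin{proof}
Let $\kappa_1>0$ be a small multiple of $\kappa$. For $a\in\Lambda$ let $A_a$ be the union of the $y$-near cells, with $\ell=\theta$. By Lemma \ref{lem:window}, Lemma \ref{lem:deficit} and Markov's inequality, we may choose $Q$ and then $y$, depending on $\kappa_1$, so that $\hat\varphi$ jumps across $a$ at a point of $A_a$ with probability at least $1-\kappa_1$.

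Divide $\Lambda$ into $n=\lceil1/(\kappa_1h)\rceil$ equal intervals $[a_j,a_{j+1}]$ and set $A=\bigcup_jA_{a_j}$. By Lemma \ref{lem:near}, the expected number of cells in $A$ is at most $C_\kappa/h$.

Call $j$ \emph{good} if $\hat\varphi$ jumps across $a_j$ at a point of $A_{a_j}$ and takes no value in $[a_j,a_{j+1}]$. In that case the jump covers all of $[a_j,a_{j+1}]$. By Lemma \ref{lem:iso}, the expected number of indices that are not good is at most $\kappa_1n+C/h\le C\kappa_1n$. Two applications of Markov's inequality show that, with probability at least $1-\kappa$, the set $A$ has at most $C_\kappa/h$ cells and at least half of the indices are good.
\end{proof}

\subsection{A small shift: proof of Theorem \ref{thm:lower}}

We push some of the points with large positive noise slightly to the right, in the places where $\hat\varphi$ is predicted to jump. This increases $\cZ(x')$ noticeably but changes the law of the sample only by a bounded amount. For this way of bounding fluctuations from below, see \cite{Chatterjee}.

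Set $\sigma=N^{1/3}\sqrt\theta\ge N^{1/12}$. Let $A$ be as in Lemma \ref{lem:predict} and define the $\cG$-measurable vector $w\in\{0,1\}^N$ by
\[
w_i=1\quad\text{if and only if}\quad\operatorname{dist}(T_i,A)\le3\theta\ \text{ and }\ 1\le g_i\le2 .
\]
On the events of Lemma \ref{lem:predict} and Lemma \ref{lem:design}(ii) we have $\sum_iw_i\le C_\kappa N\theta/h$. Redefine $w=0$ whenever this inequality fails. Then, with $s=\sqrt{h/(N\theta)}$, always
\begin{equation}\label{eq:CM}
\|sw\|^2\le C_\kappa .
\end{equation}

Put $f=\hat\varphi-\varphi_0$, and let $\Omega$ be the intersection of the two events just mentioned with the following typical events.
\begin{itemize}
\item $|T_i|,|\xi_i|\le C\sqrt{\log N}$ for every $i$.
\item $|f|\le1/2$ on the $1$-neighbourhood of $J$. This is typical because $\hat\varphi$ is monotone and $\varphi_0$ is Lipschitz: a violation would force $|f|>1/4$ at $cN$ sample points, contrary to Lemma \ref{lem:iso}.
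\item For all $u\in J$ and $N^{-1}\log^2N\le\ell\le\theta$, at least $cN\ell$ indices satisfy $T_i'\in[u-\ell,u)$, $|\xi_i|\le1$ and $1\le g_i\le2$. This is typical by Bernstein's inequality and a union bound over a grid of intervals.
\end{itemize}
Thus $\P(\Omega)\ge1-2\kappa$.

Keep $\cG$ fixed and write $\cZ(x')=\Psi(\xi)$. Let $k$ be an integer that does not depend on $N$. We claim that on $\Omega$,
\begin{equation}\label{eq:gain}
\Psi(\xi+\lambda sw)\ge\Psi(\xi)+c\lambda\sigma\qquad\text{for every }\lambda\in[1/k,1].
\end{equation}
The shift moves each $T_i'$ with $w_i=1$ to the right by $\ell=\lambda s\tau\le\theta$, and $N\ell\ge\lambda\sigma/2$. Using the old maximizer $\hat\varphi$ for the new configuration,
\[
\Psi(\xi+\lambda sw)-\Psi(\xi)\ge\sum_{i}w_i\big(f(T_i'+\ell)-f(T_i')\big)\big(2g_i-f(T_i'+\ell)-f(T_i')\big).
\]
When $w_i=1$ the last factor lies in $[1,5]$. Hence the right-hand side is at least
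\[
\int\big|\{i:w_i=1,\ T_i'\in[u-\ell,u)\}\big|\,d\hat\varphi(u)-5L\ell\sum_iw_i .
\]
If $u\in A$, then each of the $cN\ell$ indices in the third condition on $\Omega$ satisfies $|T_i-u|\le3\theta$, and so has $w_i=1$. Therefore the integral is at least $cN\ell|\Lambda|/2$. The second term is at most $C_\kappa N\ell\cdot\theta/h=o(N\ell)$. This proves \eqref{eq:gain}.

Now let $\eta=c/(3k)$, with $c$ as in \eqref{eq:gain}, and put
\[
E=\Omega\cap\{|\Psi(\xi)-\cZ(x)|\le\eta\sigma\}.
\]
For $j=1,\dots,k$ let $E_j$ be the image of $E$ under the shift $\xi\mapsto\xi+(j/k)sw$. The sets $E_j$ are pairwise disjoint. Otherwise two points of $E$ would differ by $\lambda sw$ for some $\lambda\in[1/k,1]$, and \eqref{eq:gain} would give $2\eta\ge c/k$. By \eqref{eq:CM}, the density of the shifted law has second moment at most $e^{C_\kappa}$, and the Cauchy--Schwarz inequality yields $\P(E)^2\le e^{C_\kappa}\P(E_j)$. Summing over $j$, we get $\P(E)^2\le e^{C_\kappa}/k$, which is at most $\kappa^2$ for a suitable $k$. Thus the probability in Theorem \ref{thm:lower} is at most $3\kappa$, and $\kappa$ was arbitrary. \qed

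\section{Proof of Theorem \ref{thm:intro}}\label{sec:final}

We begin by relating $S$ to the overfit.

\begin{lemma}\label{lem:reduction}
Fix $x\in S^{d-1}$ and let $\delta=\|x-x_0\|$. The following hold on a typical event.
\begin{enumerate}
\item[(i)] $|S(x')-S(x)|\le C\log^2N$ for every $x'\in S^{d-1}$ with $\|x'-x\|\le N^{-2}$.
\item[(ii)] If $\delta\ge N^{-1/5}$, then $S(x)\ge\|g\|^2+\sqrt N$.
\item[(iii)] If $\delta\le N^{-1/5}$, then
\[
cN\delta^2-C\log^3N\le S(x)-\|g\|^2+\cZ(x)\le CN\delta^2+C\log^3N .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Clipping a link at $\pm\max_i|Y_i|$ does not increase the squared error. We may therefore consider only links $\varphi\in\cM$ with $\|\varphi\|_{BV}\le C\sqrt{\log N}$.

(i) We have $|\inr{X_i,x'}-T_i|\le1/N$, and by Lemma \ref{lem:design}(ii) an interval of length $2/N$ contains at most $C\log N$ of the $T_i$. Hence
\[
\sum_i|\varphi(\inr{X_i,x'})-\varphi(T_i)|\le\sum_i\big(\varphi(T_i+1/N)-\varphi(T_i-1/N)\big)\le C\log^{3/2}N,
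\]
and the two squared errors differ by at most $C\log^2N$.

(ii) For a bounded $\varphi\in\cM$ we have $\E\varphi(\inr{X,x})X=\lambda x$ with $\lambda\ge0$. Likewise $\E\varphi_0(\inr{X,x_0})X=\lambda_0x_0$, with $\lambda_0>0$. By Bessel's inequality,
\begin{equation}\label{eq:bessel}
\E\big(\varphi(\inr{X,x})-\varphi_0(\inr{X,x_0})\big)^2\ge\|\lambda x-\lambda_0x_0\|^2\ge\lambda_0^2\delta^2/4 .
\end{equation}
Expand $\sum_i(Y_i-\varphi(T_i))^2$. Apply Bernstein's inequality to $\sum_iY_i^2$, and Lemma \ref{lem:design}(iv) to $\sum_iY_i\varphi(T_i)$ and $\sum_i\varphi^2(T_i)$. This gives $S(x)\ge N+cN\delta^2-C\sqrt N\log^2N$. The claim follows because $\|g\|^2\le N+C\sqrt{N\log N}$ and $N\delta^2\ge N^{3/5}$.

(iii) Put $m=(\varphi_0(T_i))_{i=1}^N$ and $e_i=\varphi_0(\inr{X_i,x_0})-m_i$, so that $Y=m+g+e$. Let $\cC_x=\{(\varphi(T_i))_{i=1}^N:\varphi\in\cM\}$ and
\[
F(y)=\max_{v\in\cC_x}\big\{2\inr{y,v-m}-\|v-m\|^2\big\}.
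\]
Then $\cZ(x)=F(g)$ and $S(x)=\|g+e\|^2-F(g+e)$, and so
\[
S(x)-\|g\|^2+\cZ(x)=\|e\|^2+2\inr{g,e}-\big(F(g+e)-F(g)\big).
\]
Since $|e_i|\le L|\inr{X_i,x-x_0}|$, Bernstein's inequality and \eqref{eq:bessel} give $cN\delta^2\le\|e\|^2\le CN\delta^2$. Also, $|\inr{g,e}|\le C\delta\sqrt{N\log N}$.

Let $m+r^0$ and $m+r^1$ be the maximizers in $F(g)$ and $F(g+e)$. Then
\[
2\langle e,r^0\rangle\le F(g+e)-F(g)\le2\langle e,r^1\rangle .
\]
Each $r\in\{r^0,r^1\}$ has the form $(f(T_i))_{i=1}^N$ with $\|f\|_{BV}\le C\sqrt{\log N}$. By Lemma \ref{lem:iso}, and since projections are contractions, $\|r\|\le C_0N^{1/6}+\|e\|$.

Write $e=\bar e+\zeta$, where $\bar e_i=\E[e_i\mid T_i]$. If $\theta$ is the angle between $x$ and $x_0$, then $\bar e_i=\int\varphi_0(\rho T_i+\tau s)\,d\gamma(s)-\varphi_0(T_i)$, and Taylor's formula gives $|\bar e_i|\le C\delta^2(1+|T_i|)$. Thus
\[
|\inr{\bar e,r}|\le C\delta^2\sqrt{N\log N}\,\big(N^{1/6}+\delta\sqrt N\big)=o(N\delta^2).
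\]
The $\zeta_i$ are centred given $T_i$ and have subgaussian norm at most $C\delta$. By Lemma \ref{lem:design}(iv), $|\inr{\zeta,r}|\le C\delta\sqrt N\log^{3/2}N$. It remains to note that $\delta\sqrt N\log^{3/2}N\le\varepsilon N\delta^2+\varepsilon^{-1}\log^3N$ for every $\varepsilon>0$.
\end{proof}

With probability at least $1-CN^{-8d}$, Lemma \ref{lem:reduction} holds for all $x\in\cN$ at once. Let $\tilde x$ be a point of $\cN$ nearest to $\hat x$. On that event $S(\tilde x)\le\|g\|^2+C\log^2N$, so $\|\tilde x-x_0\|\le N^{-1/5}$ by part (ii). Parts (i) and (iii) then give
\begin{equation}\label{eq:basic}
\big(S(x_0)-S(\hat x)\big)+cN\|\tilde x-x_0\|^2\le\cZ(\tilde x)-\cZ(x_0)+C\log^3N,
\end{equation}
where both terms on the left are nonnegative.

\begin{proof}[Proof of Theorem \ref{thm:intro}(a)]
Let $j\ge0$ and $\delta=2^jN^{-4/9}\le2N^{-1/5}$. If $\delta/2<\|\tilde x-x_0\|\le\delta$, then the left-hand side of \eqref{eq:basic} is at least $c4^jN^{1/9}$. Apply Theorem \ref{thm:upper} with $t=c'2^{3j/2}$; this is allowed once $j$ exceeds a constant $j_0$. It bounds the right-hand side by
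\[
C\big(c'4^jN^{1/9}+2^{3j/4}N^{1/12}\sqrt{\log N}+2^{3j/2}\log^3N\big),
\]
which is smaller than $c4^jN^{1/9}$ if $c'$ is small and $N$ is large. So $\tilde x$ lies in the $j$-th shell with probability at most $C\exp(-c8^j)+CN^{-7d}$. Sum over the shells, of which there are at most $C\log N$, and recall that $\|\hat x-\tilde x\|\le N^{-2}$. Small values of $t$ and $N$ are covered by increasing $c_1$.
\end{proof}

For part (b) we show first that the true direction is beaten by a definite margin.

\begin{lemma}\label{lem:margin}
For every $\kappa>0$ there is $\eta>0$ such that
\[
\limsup_{N\to\infty}\ \P\big(S(x_0)-S(\hat x)\le\eta N^{1/9}\big)\le\kappa .
\]
\end{lemma}

\begin{proof}
Denote the event in question by $\mathcal B$. Fix an integer $k\ge2/\kappa$ and some $\eta_1>0$. Let $x_1,\dots,x_k$ be consecutive points on a great circle, at angles $\theta=\eta_1N^{-4/9}$ from one another. Put $\eta_2=2\eta+Ck^2\eta_1^2$ and
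\[
E_j=\big\{\cZ(x_l)\le\cZ(x_j)+\eta_2N^{1/9}\text{ for every }l\le k\big\}.
\]
The law of $\cZ$ is orthogonally invariant, so when estimating $\P(E_j)$ we may assume that $x_j=x_0$. By Lemma \ref{lem:reduction}(iii), on a typical event,
\[
\cZ(x_l)-\cZ(x_0)\le S(x_0)-S(x_l)+CN(k\theta)^2+C\log^3N .
\]
As $S(x_l)\ge S(\hat x)$, it follows that $\P(E_j)\ge\P(\mathcal B)-o(1)$ for every $j$.

On the other hand, $|\cZ(x_j)-\cZ(x_l)|\le\eta_2N^{1/9}$ on $E_j\cap E_l$. Let $\eta_3$ be the constant that Theorem \ref{thm:lower} provides for the probability $k^{-2}$. Choose $\eta_1$, and then $\eta$, so small that $\eta_2\le\eta_3\sqrt{\eta_1}$. Since $N^{1/3}\sqrt\theta=\sqrt{\eta_1}N^{1/9}$, we get $\P(E_j\cap E_l)\le k^{-2}$ for $j\ne l$. By the Bonferroni inequality, $\sum_j\P(E_j)\le3/2$. Hence $\P(\mathcal B)\le2/k+o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:intro}(b)]
Let $\varepsilon>0$ and $t\ge1$. By \eqref{eq:basic} and Theorem \ref{thm:upper} with $\delta=2\varepsilon N^{-4/9}$, outside an event of probability $Ce^{-t^2}+o(1)$,
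\begin{equation}\label{eq:close}
\|\hat x-x_0\|\le\varepsilon N^{-4/9}\quad\Longrightarrow\quad S(x_0)-S(\hat x)\le Ct\sqrt\varepsilon\,N^{1/9}.
\end{equation}
Choose $t$ so that $Ce^{-t^2}\le\kappa/2$, and let $\eta$ be given by Lemma \ref{lem:margin} for $\kappa/2$. If $Ct\sqrt\varepsilon\le\eta$, then $\P(\|\hat x-x_0\|\le\varepsilon N^{-4/9})\le\kappa+o(1)$.
\end{proof}

\appendix

\section{An application to the likelihood ratio statistic}\label{app:application}

Under Assumption \ref{ass}, $S(x_0)-S(\hat x)$ is twice the logarithm of the profile likelihood ratio for the hypothesis that the index is $x_0$. In a regular model such a statistic has a $\chi^2$ limit. Here it diverges.

\begin{corollary}
For every $\kappa>0$ there is $\eta>0$ such that, for all large $N$, with probability at least $1-\kappa$,
\[
\eta N^{1/9}\le S(x_0)-S(\hat x)\le\eta^{-1}N^{1/9}.
\]
\end{corollary}

\begin{proof}
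The lower bound is Lemma \ref{lem:margin}. The upper bound follows from Theorem \ref{thm:intro}(a) and \eqref{eq:close}, with $\varepsilon$ and $t$ large.
\end{proof}

In particular, for any fixed $q$, the confidence region $\{x:S(x)\le S(\hat x)+q\}$ contains $x_0$ with probability tending to zero.

\section{On Lemma \ref{lem:design} and Lemma \ref{lem:iso}}\label{app:standard}

\subsection{Proof of Lemma \ref{lem:design}}

Part (i) is a union bound. For the other parts, consider the grid of mesh $1/N$ in $[-N,N]$. On a typical event all the $T_i$ and $T_i'$ lie in this interval, and each cell of the grid contains at most $C\log N$ of them. It is therefore enough to treat thresholds that belong to the grid, and there are only polynomially many of those. Part (ii) is now Bernstein's inequality.

For (iii), an index $i$ belongs to $U(u)\triangle U'(u)$ only if $s\mapsto T_i\cos s+\xi_i\sin s$ hits the level $u$ during $[0,\theta]$. By Rice's formula this has probability at most $\frac\theta\pi e^{-u^2/2}$. Moreover, $|U(u)|-|U'(u)|$ has mean zero. Both estimates follow from Bernstein's inequality.

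For (iv), Hoeffding's inequality handles the indicators of half-lines with an endpoint on the grid. Moving the endpoint inside a cell changes the sum by at most $Cb\log^{3/2}N$ and its mean by at most $Cb\sqrt N$. A function of bounded variation is a mixture of constants and indicators of half-lines, with total mass at most $C\|f\|_{BV}$. \qed

\subsection{Proof of Lemma \ref{lem:iso}}

These estimates are contained in \cite{MW}; we give the short argument. For $v\in\cC$,
\[
2\inr{z,v-\mu}-\|v-\mu\|^2=2\int_\R\sum_{j=1}^N(z_j+\mu_j-a)\big(1_{\{v_j>a\}}-1_{\{\mu_j>a\}}\big)\,da .
\]
For fixed $a$, the sum runs over consecutive indices that start where $\mu$ crosses $a$, and its terms are $\pm z_j-|\mu_j-a|$. Let $n_a=|\{j:|\mu_j-a|\le h\}|$. A standard gaussian walk satisfies $\E\max_{k\ge0}(\Sigma_k-hk)\le1/(2h)$. Together with Doob's inequality for the first $n_a$ steps, this shows that the expected maximum of the sum over $v$ is at most $4\sqrt{n_a}+1/h$. If $|a|\ge L+1$, then every step has drift at most $-(|a|-L)$, and the expected maximum is at most $C\exp(-(|a|-L)^2/2)$. Since $\int n_a\,da=2Nh$,
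\[
\E F_\mu(z)\le C\big(\sqrt{Nh}+1/h\big)\le CN^{1/3}.
\]

Put $\hat r=\hat v-\mu$. As $\mu\in\cC$, the projection property gives $\|\hat r\|^2\le\inr{z,\hat r}$, and so $\|\hat r\|^2\le\inr{z,\hat r}\le F_\mu(z)$. The map $z\mapsto\|\hat r\|$ is $1$-Lipschitz, and the bound on $\|\hat r\|$ follows from gaussian concentration. The bound on $\|\hat v\|_\infty$ holds because $\|\hat v\|_\infty\le\|\mu+z\|_\infty$. Finally, $\hat v$ is obtained by averaging $\mu+z$ over its level sets, so the divergence of $z\mapsto\hat v$ is almost everywhere the number of distinct coordinates of $\hat v$. By gaussian integration by parts, the expectation of this number is $\E\inr{z,\hat r}\le CN^{1/3}$. \qed

\end{document}
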